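\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, stmaryrd, enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\J}{J}
\DeclareMathOperator{\ir}{ir}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
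\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\E}{E}

\title{Minimal fillings in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a Hadamard surface, or a Hadamard \(n\)-manifold with sectional curvature in \([-1-\frac{1}{2n},-1]\). We show that every metric space containing \(X\) retracts onto \(X\) without increasing the inscribed Riemannian \(n\)-volume. Hence all compact domains in \(X\) minimize the corresponding mass among rectifiable currents and are unique minimal fillings. This confirms a conjecture of Burago and Ivanov for these manifolds. As an application, we prove the marked length spectrum rigidity conjecture of Burns and Katok in all dimensions, provided that one of the two metrics satisfies the above pinching condition.
\end{abstract}

\maketitle

\section{Introduction}

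\subsection{Motivation}
A compact Riemannian manifold with boundary is a \textit{minimal filling} if its volume cannot be decreased, even by changing the topology of the interior, without shortening the distance between two boundary points. The notion goes back to Gromov \cite{gromov}. Burago and Ivanov \cite{bi-2010} conjectured that every simple manifold is a minimal filling. Here, \textit{simple} means that the boundary is strictly convex and that any two points are joined by a unique geodesic, which has no conjugate points. They proved this for small perturbations of a Euclidean or hyperbolic region \cite{bi-2010, bi-2013}, and Ruan \cite{ruan} treated the other negatively curved symmetric spaces. In these results the region is fixed first, and the admissible perturbations depend on it. In dimension two the conjecture is known if only discs are allowed to compete \cite{ivanov-2002}. With competitors of arbitrary genus it has Gromov's filling area conjecture as a limiting case; see \cite{chen-li-zhong, zust} for recent work on the latter, and \cite{helly} for a discrete analogue of minimal fillings.

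Filling problems lead to Finsler geometry, since Riemannian filling volumes agree with Finsler filling volumes for the inscribed Riemannian volume \cite{ivanov-2009}. Basso \cite{basso} suggests studying them by means of metric currents with a Finsler mass, and singles out this volume as a case of particular interest. For convex bodies in normed spaces, filling minimality among currents is studied in \cite{bcs}.

In this article, we solve the minimization problem for the inscribed Riemannian mass in a class of manifolds defined by curvature bounds alone. The argument is insensitive to the size of the region and commutes with isometries. For this reason it also applies to closed manifolds, where it yields marked length spectrum rigidity.

\subsection{Compressing retractions}
Throughout, \(n\geq 2\), manifolds are connected, and Riemannian metrics are smooth. A \textit{Hadamard manifold} is a complete simply connected Riemannian manifold of non-positive sectional curvature. We say that a Riemannian \(n\)-manifold is \textit{well pinched} if, after rescaling the metric,
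\begin{equation}\label{eq:pinching}
-1-\frac{1}{2n}\leq \sec\leq -1 .
\end{equation}
The inscribed Riemannian Jacobian of a semi-norm \(s\) on \(\R^n\) is
\[
\J^{\ir}(s)=\inf\big\{\abs{\det L}^{-1} \,:\, L\in \GL(n,\R),\ s\circ L\leq \abs{\,\cdot\,}\big\}.
\]
We write \(\md_p\varphi\) for Kirchheim's metric differential \cite{kirchheim} of a Lipschitz map \(\varphi\) from a subset of \(\R^n\) to a metric space. For a linear map between Euclidean \(n\)-spaces, \(\Jac\) is the absolute value of the determinant.

\begin{definition}\label{def:compressing}
Let \(Z\) be a metric space and \(X\) a Riemannian \(n\)-manifold. A Lipschitz map \(P\colon Z\to X\) is \textit{compressing} if for every Borel set \(A\subset \R^n\), every Lipschitz map \(\varphi\colon A\to Z\) and almost every \(p\in A\) the following holds. Whenever \(L\in \GL(n,\R)\) satisfies \(\md_p\varphi\circ L\leq\abs{\,\cdot\,}\), then
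\[
\Jac\big(D_p(P\circ\varphi)\circ L\big)\leq 1,
\]
with equality only if \(D_p(P\circ\varphi)\circ L\) is a linear isometry.
\end{definition}

In particular \(\Jac D_p(P\circ\varphi)\leq \J^{\ir}(\md_p\varphi)\), so compressing maps do not increase the inscribed Riemannian volume. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let \(X\) be an \(n\)-dimensional Hadamard manifold. Suppose that \(n=2\) or that \(X\) is well pinched. Then every metric space \(Z\) which contains \(X\) isometrically admits a compressing \(2\sqrt n\)-Lipschitz retraction \(P\colon Z\to X\).
\end{theorem}

Lipschitz retractions onto such manifolds, without sharp control of volume, were constructed by Lang, Pavlovi\'c and Schroeder \cite{lps}.

\subsection{Minimal fillings}
Let \(T\) be an \(n\)-dimensional rectifiable current, with real multiplicities, in a complete metric space \(Z\). It can be written as \(T=\sum_i\varphi_{i\#}\bb{\theta_i}\), where the maps \(\varphi_i\colon K_i\to Z\) are bi-Lipschitz embeddings of compact subsets of \(\R^n\) with disjoint images and \(\theta_i\in L^1(K_i)\); see \cite[Theorem~4.5]{ak} and \cite[Section~3]{basso}. Its inscribed Riemannian mass is
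\[
\mass^{\ir}(T)=\sum_i\int_{K_i}\abs{\theta_i(p)}\,\J^{\ir}(\md_p\varphi_i)\,dp .
\]

\begin{theorem}\label{thm:filling}
Let \(X\) be as in Theorem~\ref{thm:main}, with a fixed orientation, and let \(D\subset X\) be a compact domain with smooth boundary.
\begin{enumerate}
\item If \(Z\supset X\) is a complete metric space and \(T\) is a rectifiable \(n\)-current in \(Z\) with \(\partial T=\partial\bb{D}\), then \(\mass^{\ir}(T)\geq \vol(D)\).
\item Let \(M\) be a compact oriented Riemannian \(n\)-manifold with \(\partial M=\partial D\) as oriented manifolds, and suppose that \(d_M(x,y)\geq d_X(x,y)\) for all \(x,y\in\partial D\). Then \(\vol(M)\geq\vol(D)\). Equality holds if and only if there is an isometry \(M\to D\) fixing the boundary.
\end{enumerate}
\end{theorem}

For \(n=2\) there is no pinching assumption and no restriction on the genus of \(M\).

\subsection{Applications to marked length spectra}
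For a loop \(c\) in a closed Riemannian manifold \(N\), let \(\ell_N(c)\) be the least length in its free homotopy class. The function \(\ell_N\) is the \textit{marked length spectrum}. Burns and Katok \cite{burns-katok} conjectured that it determines a closed negatively curved manifold up to isometry. This was proved for surfaces by Otal \cite{otal} and Croke \cite{croke}. In higher dimensions it holds within a conformal class by Katok \cite{katok}, if one of the manifolds is locally symmetric by Hamenst\"adt \cite{hamenstadt} and Besson, Courtois and Gallot \cite{bcg}, and for two metrics that are \(C^k\)-close, with \(k\) large, by Guillarmou and Lefeuvre \cite{gl}. A companion question is whether an inequality between marked length spectra implies the same inequality between volumes. Croke and Dairbekov \cite{croke-dairbekov} proved this for two negatively curved metrics on a surface. We obtain the following result, in which nothing is assumed about the curvature of \(M\).

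\begin{theorem}\label{thm:closed}
Let \(M\) and \(N\) be closed oriented Riemannian \(n\)-manifolds, where \(N\) is well pinched or a negatively curved surface. Let \(F\colon M\to N\) be a continuous map such that \(\ell_N(F\circ c)\leq \ell_M(c)\) for all loops \(c\) in \(M\). Then
\[
\vol(M)\geq\abs{\deg F}\cdot\vol(N),
\]
with equality if and only if \(F\) is homotopic to a Riemannian covering.
\end{theorem}

\begin{corollary}\label{cor:mls}
Let \(M\) and \(N\) be closed negatively curved manifolds and suppose that \(N\) is well pinched. Then every homotopy equivalence \(M\to N\) which preserves the marked length spectrum is homotopic to an isometry.
\end{corollary}

The well pinched metrics contain a \(C^2\)-neighborhood of every hyperbolic metric on a closed manifold. In each dimension \(n\geq 4\) they also occur on the manifolds of Gromov and Thurston \cite{gromov-thurston}, which carry no hyperbolic metric; see \cite{ontaneda} for many more examples. To our knowledge, in dimension \(n\geq 3\) only locally symmetric metrics were previously known to be determined by their marked length spectrum among all negatively curved metrics.

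We do not prove the conjectures of Burago--Ivanov and Burns--Katok in full, and we do not expect the constant in \eqref{eq:pinching} to be optimal. Without any pinching, our method gives the following local statement. It replaces the \(C^k\)-closeness in the volume inequality of \cite{gl} by a one-sided \(C^0\)-bound.

\begin{theorem}\label{thm:local}
For every closed negatively curved manifold \((N,g)\) there is \(\kappa>0\) with the following property. If \(g'\) is a Riemannian metric on \(N\) with \(g'\leq(1+\kappa)^2g\) and \(\ell_{g'}\geq\ell_g\), then \(\vol(N,g')\geq\vol(N,g)\). Equality holds if and only if the identity is homotopic to an isometry \((N,g')\to(N,g)\).
\end{theorem}

\subsection{Strategy of the proof}
The overall plan is that of Besson, Courtois and Gallot \cite{bcg} and of Burago and Ivanov \cite{bi-2010,bi-2013}. One maps the competitor to a space of functions and projects back by taking the zero of an averaged vector field. The estimate for the derivative of this field with respect to the function, by Bessel's inequality, is also modeled on their work. Their fields are built from Busemann or boundary distance functions. Moving the base point then requires a comparison of visual measures, which is hard to control on large regions of variable curvature.

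The new ingredient is the choice of the field. We average the signed distances to the \textit{walls} \(\exp_x(v^\perp)\) over all unit vectors \(v\) at \(x\), and compare different base points by parallel transport, which preserves the measure on the unit sphere. If \(x\) moves in the direction \(v\), non-positive curvature makes the whole wall advance at least as fast as \(x\). If \(x\) moves orthogonally to \(v\), the wall stays in place when it is totally geodesic. In general, its displacement is bounded by a multiple of the excess speed gained in the first case, and this multiple is small under pinching. This is Lemma~\ref{lem:wall}. In Euclidean space, the zero of our field is given by the classical formula for the Steiner point, and we keep this name.

\section{Basic properties of injective hulls}

Let \(X\) be a metric space and write \(d_x=d(x,\cdot)\). Let \(\Delta(X)\) be the set of all \(f\colon X\to\R\) with \(f(x)+f(y)\geq d(x,y)\) for all \(x,y\in X\). For such \(f\) we put \(f^*(x)=\sup_y\,(d(x,y)-f(y))\). The \textit{injective hull} of \(X\) is
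\[
\E(X)=\{f\in\Delta(X): f=f^*\},
\]
equipped with the supremum metric. We use the following facts, due to Isbell and Dress, for which we refer to \cite[Section~3]{lang}. Every \(f\in\E(X)\) is \(1\)-Lipschitz and satisfies
\begin{equation}\label{eq:hull-distance}
\norm{f-d_x}_\infty=f(x).
\end{equation}
The map \(x\mapsto d_x\) is an isometric embedding of \(X\) into \(\E(X)\). Lipschitz maps from a subset of a metric space to \(\E(X)\) extend to the whole space with the same constant; in particular, \(\E(X)\) is geodesic. Finally, the iterates of \(f\mapsto\frac12(f+f^*)\) converge pointwise to a retraction \(\pr\colon\Delta(X)\to\E(X)\) with
\[
\pr(f)\leq f\qquad\text{and}\qquad\norm{\pr(f)-\pr(f')}_\infty\leq\norm{f-f'}_\infty .
\]
By construction, \(\pr\) commutes with the action \(f\mapsto f\circ\gamma^{-1}\) of the isometries \(\gamma\) of \(X\).

\begin{lemma}\label{lem:gluing}
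Let \(Z\) be a metric space, \(A\subset Z\) a non-empty subset and \(\delta\geq0\). Suppose that \(F\colon A\to X\) satisfies \(d(F(q),F(q'))\leq d_Z(q,q')+2\delta\) for all \(q,q'\in A\). Then there is a \(1\)-Lipschitz map \(\iota\colon Z\to\E(X)\) with \(\norm{\iota(q)-d_{F(q)}}_\infty\leq\delta\) for all \(q\in A\). If \(A=Z\) and \(F\) is equivariant for isometric actions of a group on \(Z\) and \(X\), then so is \(\iota\).
\end{lemma}

\begin{proof}
For \(p\in Z\) let \(f_p(y)=\inf_{q\in A}\big(d_Z(p,q)+\delta+d(F(q),y)\big)\). The assumption on \(F\) gives \(f_p\in\Delta(X)\). Moreover, \(\norm{f_p-f_{p'}}_\infty\leq d_Z(p,p')\), and \(f_q(F(q))\leq\delta\) for \(q\in A\). By \eqref{eq:hull-distance}, the map \(\iota(p)=\pr(f_p)\) has the required properties.
\end{proof}

The injective hull of a geodesic Gromov hyperbolic space lies within bounded distance of that space \cite{lang}. We need an explicit bound.

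\begin{lemma}\label{lem:thin}
Let \(X\) be a Hadamard manifold with \(\sec\leq-1\). Then every \(f\in\E(X)\) is convex, attains its minimum, and satisfies \(\min f\leq\frac12\log2\).
\end{lemma}

\begin{proof}
The function \(f=f^*\) is a supremum of convex functions that tend to infinity. Hence it is convex and has a minimum point \(o\). Suppose that \(m=f(o)>0\) and fix \(0<\epsilon<t<m\). Choose \(x\) with \(d(o,x)\geq f(x)+m-\epsilon\). Then \(d(o,x)>t\), and we let \(o'\in[o,x]\) be the point at distance \(t\) from \(o\). Since \(f(o')\geq m\), there is \(y\) with \(d(o',y)\geq f(y)+m-\epsilon>0\). As \(d(o,y)\leq f(y)+m\), we have \(d_y(o')-d_y(o)\geq-\epsilon\). By convexity, the derivative of \(d_y\) along \([o,x]\) at \(o'\) is at least \(-\epsilon/t\). So the angle \(\alpha\) at \(o'\) between \(x\) and \(y\) satisfies
\[
\lambda:=\tfrac12(1-\cos\alpha)\geq\tfrac12(1-\epsilon/t).
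\]
Let \(a=d(o',x)\), \(c=d(o',y)\) and \(l=d(x,y)\). Comparison with the hyperbolic plane gives \(\cosh l\geq\lambda\cosh(a+c)+(1-\lambda)\cosh(a-c)\). Thus \(\cosh l\pm1\geq\lambda(\cosh(a+c)\pm1)\) for both signs. Taking square roots and adding yields \(l\geq a+c+\log\lambda\). Since \(l\leq f(x)+f(y)\), we obtain \(2m\leq t+2\epsilon-\log\lambda\). Now let \(\epsilon\to0\) and then \(t\to0\).
\end{proof}

\section{Walls in Hadamard manifolds}\label{sec:walls}

In Sections~\ref{sec:walls}--\ref{sec:points}, \(X\) is an \(n\)-dimensional Hadamard manifold. If \(n\geq3\), we assume that \(-b^2\leq\sec\leq-1\) for some \(b\geq1\). We set
\[
\eta=0\quad\text{if } n=2,\qquad\qquad \eta=\tfrac12(b^2-1)\quad\text{if } n\geq3 .
\]
For a point \((x,v)\) of the unit tangent bundle \(SX\) and for \(y\in X\), let
\[
\omega(x,v;y)=\ip{\exp_x^{-1}y}{v}.
\]
The zero set of \(\omega(x,v;\cdot)\) is the \textit{wall} \(W(x,v)=\exp_x(v^\perp)\), a properly embedded smooth hypersurface. We denote the signed distance from \(y\) to this wall by
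\[
\sigma_y(x,v)=\operatorname{sgn}\big(\omega(x,v;y)\big)\cdot d\big(y,W(x,v)\big).
\]
It is \(1\)-Lipschitz in \(y\), and \(\abs{\sigma_y(x,v)}\leq d(x,y)\). A point of \(W(x,v)\) closest to \(y\) will be called a \textit{foot point}.

\begin{lemma}\label{lem:size}
Let \(y=\exp_x(re)\), where \(\abs e=1\) and \(r\geq0\). Then \(\abs{\sigma_y(x,v)}\geq r\abs{\ip ev}\). If \(\sec\leq-1\), then moreover
\[
\sinh\abs{\sigma_y(x,v)}\geq\abs{\ip ev}\sinh r\qquad\text{and}\qquad\cosh d(x,z)\leq \exp\big(r-\abs{\sigma_y(x,v)}\big)
\]
for every foot point \(z\).
\end{lemma}

\begin{proof}
The map \(\exp_x^{-1}\) is \(1\)-Lipschitz and sends the wall to \(v^\perp\), which gives the first claim. If \(\sec\leq-1\), Rauch's theorem shows that its composition with the exponential map of hyperbolic space is still \(1\)-Lipschitz. The second claim follows from the hyperbolic law of sines. If \(z\notin\{x,y\}\), the triangle \(xzy\) has a right angle at \(z\), because the geodesic through \(x\) and \(z\) lies in the wall. Hence in all cases \(\cosh r\geq\cosh d(x,z)\cosh\sigma_y(x,v)\). It remains to use that \(\cosh r\leq \exp(r-t)\cosh t\) for \(0\leq t\leq r\).
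\end{proof}

For a function \(h\) on \(SX\), the horizontal gradient \(\nabla^{\rm h}h(x,v)\in T_xX\) and the vertical gradient \(\nabla^{\rm v}h(x,v)\in v^\perp\) are defined by
\[
\frac{d}{dt}h(x(t),v(t))=\ip{\nabla^{\rm h}h}{x'}+\Big\langle\nabla^{\rm v}h,\frac{Dv}{dt}\Big\rangle .
\]
For \(\Lambda\geq1\) and a unit vector \(v\) in a Euclidean space, we consider the compact convex set
\[
C_\Lambda(v)=\big\{(1+j)v+w\,:\,0\leq j\leq\Lambda-1,\ w\perp v,\ \abs w\leq\eta j\big\}.
\]
This is a truncated cone with apex \(v\). The following lemma is the key observation of the paper.

\begin{lemma}\label{lem:wall}
For each \(y\in X\), the function \(\sigma_y\) is locally Lipschitz on \(SX\). For almost every \((x,v)\), if \(z\) is a foot point and \(r=d(x,z)\), then
\[
-\nabla^{\rm h}\sigma_y(x,v)\in C_{\cosh(br)}(v)\qquad\text{and}\qquad\abs{\nabla^{\rm v}\sigma_y(x,v)}\leq\frac{\sinh(br)}{b}.
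\]
If \(n=2\), then \(b>0\) may be any number such that \(\sec\geq-b^2\) along \([x,z]\).
\end{lemma}

\begin{proof}
Locally on \(SX\), choose linear isometries \(O_{x,v}\colon\R^{n-1}\to v^\perp\) depending smoothly on \((x,v)\). Then \(\abs{\sigma_y(x,v)}\) is the minimum of \(d(y,\exp_xO_{x,v}a)\) over \(a\in\R^{n-1}\), and it is attained with \(\abs a\leq2d(x,y)\). So \(\abs{\sigma_y}\) is locally Lipschitz. Since the sign of \(\sigma_y\) is locally constant off its zero set, \(\sigma_y\) is locally Lipschitz as well. The zero set is negligible. Hence we may fix a point \((x,v)\) at which \(\sigma_y\) is differentiable and has a value \(\sigma\neq0\).

Let \(z\) be a foot point. Write the gradient of \(\omega(x,v;\cdot)\) at \(z\) as \(q\nu\), with \(q>0\) and \(\abs\nu=1\). The segment \([z,y]\) is orthogonal to the wall and meets it only at \(z\), so \(y=\exp_z(\sigma\nu)\). Let \((x(t),v(t))\) be a smooth curve through \((x,v)\) at \(t=0\), and let \(\dot\omega\) be the derivative of \(\omega(x(t),v(t);z)\) at \(t=0\). By the implicit function theorem, there is a smooth function \(\lambda\) with \(\lambda(0)=0\) and \(\lambda'(0)=-\dot\omega/q\) such that \(\exp_z(\lambda(t)\nu)\in W(x(t),v(t))\). Therefore
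\[
\abs{\sigma_y(x(t),v(t))}\leq\abs{\sigma-\lambda(t)},
\]
with equality at \(t=0\). It follows that the derivative of \(\sigma_y\) along the curve is \(\dot\omega/q\). The vector field \(x\mapsto\exp_x^{-1}z\) is the gradient of \(-\frac12d_z^2\). Denoting by \(H\) the Hessian of \(\frac12d_z^2\) at \(x\), we conclude that
\begin{equation}\label{eq:gradients}
-\nabla^{\rm h}\sigma_y(x,v)=\frac{Hv}{q}\qquad\text{and}\qquad\nabla^{\rm v}\sigma_y(x,v)=\frac{\exp_x^{-1}z}{q}.
\end{equation}

If \(r=0\), then \(H\) is the identity and \(q=1\), and we are done. Suppose that \(r>0\). Since \(q\nu=(D_z\exp_x^{-1})^*v\), Rauch's theorem gives
\begin{equation}\label{eq:q}
\frac{br}{\sinh(br)}\leq q\leq1 .
\end{equation}
This proves the bound for the vertical gradient. Now write \(Hv/q=(1+j)v+w\) with \(w\perp v\). The hyperplane \((\exp_x^{-1}z)^\perp\) is invariant under \(H\), and it contains \(v\) because \(z\) lies on the wall. By Hessian comparison, the eigenvalues of \(H\) on this hyperplane lie in \([1,br\coth(br)]\). Together with \eqref{eq:q}, this gives \(1\leq1+j\leq\cosh(br)\). If \(n=2\), the hyperplane is spanned by \(v\), and so \(w=0\).

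If \(n\geq3\), the eigenvalues lie in \([1+\phi(r),1+\phi(br)]\), where
\[
\phi(r)=r\coth r-1=\sum_{k=1}^\infty\frac{2r^2}{r^2+k^2\pi^2}.
\]
The series shows that \(\phi(br)\leq b^2\phi(r)\). The component of \(Hv\) orthogonal to \(v\) is at most half as long as the above interval. Since \(q\leq1\), we get
\[
\abs w\leq\frac{\phi(br)-\phi(r)}{2q}\leq\eta\,\frac{\phi(r)}{q}\leq\eta\,\frac{\ip{Hv}{v}-q}{q}=\eta j . \qedhere
\]
\end{proof}

\section{Steiner fields}\label{sec:fields}

\subsection{The derivative in the base point}
We consider functions \(f\colon Y\to\R\) on a subset \(Y\subset X\), together with an open set \(U\subset X\), in one of the following situations.
\begin{enumerate}[label=(\Alph*)]
\item\label{it:A} We have \(-b^2\leq\sec\leq-1\), \(Y=X\), \(f\in\E(X)\), and \(U=\{f<R\}\) for some \(R>0\).
\item\label{it:B} We have \(n=2\), \(Y\) is compact and non-empty, \(f\) is bounded, and \(U\) is a ball.
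\end{enumerate}
In both situations \(U\) is convex. With \(dv\) denoting the uniform probability measure on the unit sphere \(S_xX\), we define
\[
h_f(x,v)=\sup_{y\in Y}\big(\sigma_y(x,v)-f(y)\big)\qquad\text{and}\qquad V_f(x)=n\int_{S_xX}h_f(x,v)\,v\,dv .
\]
The function \(h_f\) is lower semicontinuous and locally bounded; in situation \ref{it:A} we have \(\abs{h_f(x,v)}\leq f(x)\). We call \(V_f\) the \textit{Steiner field} of \(f\). Since \(n\int\ip ev^2\,dv=1\) for every unit vector \(e\),
\begin{equation}\label{eq:f-dependence}
\abs{h_f-h_{f'}}\leq\norm{f-f'}_\infty\qquad\text{and}\qquad\abs{V_f-V_{f'}}\leq\sqrt n\,\norm{f-f'}_\infty .
\end{equation}
If \(f=d_y|_Y\) with \(y\in Y\), then \(h_f=\sigma_y\), and in particular \(V_f(y)=0\).

Let \(\cQ_\Lambda\) be the set of linear maps \(Q\colon\R^n\to\R^n\) of the form
\[
Q\xi=n\int_{S^{n-1}}\ip{G(v)}{\xi}\,v\,dv,
\]
where \(G\) is measurable and \(G(v)\in C_\Lambda(v)\) almost everywhere. The set of these \(G\) is convex and weak-\(*\) compact in \(L^\infty\), so \(\cQ_\Lambda\) is convex and compact. It is invariant under orthogonal conjugation and therefore makes sense on each tangent space of \(X\). Here and below we use a consequence of Mazur's lemma: if the members of a weak-\(*\) convergent sequence in \(L^\infty\) take values in a closed convex set \(K_p\) at almost every point \(p\), then so does the limit.

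\begin{proposition}\label{prop:field}
The field \(V_f\) is locally Lipschitz on \(U\), and \(-\nabla V_f(x)\in\cQ_\Lambda\) for almost every \(x\in U\). In situation \ref{it:A} one can take
\begin{equation}\label{eq:Lambda}
\Lambda=\cosh(b\rho),\qquad\text{where }\rho>0\text{ and }\cosh\rho=\exp(2R).
\end{equation}
In situation \ref{it:B}, the number \(\Lambda\) depends only on \(X\), \(Y\) and \(U\).
\end{proposition}

\begin{proof}
We first consider situation \ref{it:A} and work on the part \(SU\) of \(SX\) lying over \(U\). There \(h_f>-R\), so \(h_f\) is the supremum of the functions
\[
\hat\sigma_y=\max\{\sigma_y-f(y),-R\}.
\]
If \(\hat\sigma_y(x,v)>-R\), then
\[
d(x,y)-\sigma_y(x,v)\leq f(x)+f(y)-\sigma_y(x,v)<2R .
\]
By Lemma~\ref{lem:size}, all foot points then lie within distance \(\rho\) of \(x\). By Lemma~\ref{lem:wall}, the differentials of the functions \(\hat\sigma_y\) are thus essentially bounded on \(SU\), independently of \(y\), and \(-\nabla^{\rm h}\hat\sigma_y\in C_\Lambda(v)\) almost everywhere on \(\{\hat\sigma_y>-R\}\).

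In particular, the functions \(\hat\sigma_y\) are locally uniformly Lipschitz. Hence \(h_f\) is locally Lipschitz on \(SU\), and by separability there are points \(y_1,y_2,\ldots\) such that \(h_k=\max_{i\leq k}\hat\sigma_{y_i}\) converges locally uniformly to \(h_f\). On a given relatively compact open subset of \(SU\) we have \(h_k>-R\) for large \(k\). Almost everywhere, the differential of \(h_k\) is that of one of the functions realizing the maximum, and so \(-\nabla^{\rm h}h_k\in C_\Lambda(v)\). These gradients converge weak-\(*\), and we conclude that \(-\nabla^{\rm h}h_f(x,v)\in C_\Lambda(v)\) almost everywhere on \(SU\).

In situation \ref{it:B}, the segments from \(x\in U\) to the foot points of all \(y\in Y\) stay in one compact set, on which the curvature is bounded. So the same argument applies with \(\hat\sigma_y=\sigma_y-f(y)\).

In both situations, \(V_f\) is therefore locally Lipschitz on \(U\). For almost every \(x\in U\), the function \(h_f\) is differentiable at almost every point of \(S_xX\). Parallel transport preserves \(dv\), so dominated convergence gives
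\[
\nabla_\xi V_f(x)=n\int_{S_xX}\ip{\nabla^{\rm h}h_f(x,v)}{\xi}\,v\,dv . \qedhere
\]
\end{proof}

\subsection{A determinant estimate}
The elements of \(\cQ_\Lambda\) need not be symmetric and may shorten some vectors. The next lemma gives two conditions under which they still expand volume.

\begin{lemma}\label{lem:det}
Suppose that
\begin{equation}\label{eq:conditions}
\eta^2n\Lambda\leq1\qquad\text{or}\qquad(1+\eta)^2\,n(\Lambda-1)\leq\tfrac12 .
\end{equation}
Then every \(Q\in\cQ_\Lambda\) satisfies \(\ip{Q\xi}{\xi}\geq\frac12\abs\xi^2\) and \(\det Q\geq1\). Moreover, \(\det Q=1\) only if \(Q\) is the identity \(I\). If \(\eta=0\), then \(Q\) is symmetric and \(Q\geq I\).
\end{lemma}

\begin{proof}
Write \(G(v)=(1+j(v))v+w(v)\) as in the definition of \(C_\Lambda(v)\). Then
\[
Q=I+\Pi+n\int vw^{\top}dv,\qquad\text{where }\Pi=n\int j\,vv^{\top}dv\geq0 .
\]
This gives the last claim. Let \(t=\tr\Pi=n\int j\,dv\), so that \(0\leq t\leq n(\Lambda-1)\). If \(t=0\), then \(Q=I\). For the claims on the determinant it thus suffices to prove \(\det Q\geq1+t/4\).

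Suppose that the first condition holds. Let \(\Xi=\frac n2\int_{\{j>0\}}j^{-1}ww^{\top}dv\). Then \(\Xi\geq0\) and \(\tr\Xi\leq\eta^2t/2\leq1/2\). Where \(j>0\), we have
\[
\abs{\ip v\xi\ip w\xi}\leq\tfrac12j\ip v\xi^2+\tfrac12j^{-1}\ip w\xi^2,
\]
and \(w=0\) elsewhere. Hence the symmetric part \(S\) of \(Q\) satisfies \(S\geq I-\Xi+\frac12\Pi\geq\frac12I\). Adding a skew-symmetric matrix to a positive definite one does not decrease the determinant. Therefore
\begin{align*}
\det Q&\geq\det(I-\Xi)\cdot\det\big(I+\tfrac12(I-\Xi)^{-1/2}\,\Pi\,(I-\Xi)^{-1/2}\big)\\
&\geq\Big(1-\frac{\eta^2t}{2}\Big)\Big(1+\frac t2\Big)=1+\frac t2\Big(1-\eta^2\Big(1+\frac t2\Big)\Big).
\end{align*}
As \(1+t/2\leq n\Lambda/2\), the right-hand side is at least \(1+t/4\).

Suppose that the second condition holds. The matrix \(Q-I\) has trace \(t\), and the sum of its singular values is at most \(\tau=(1+\eta)t\). We have \(\tau\leq1/2\), which gives the first claim, and \(\tau^2\leq t/2\). The \(k\)-th elementary symmetric function of the eigenvalues of \(Q-I\) has modulus at most \(\tau^k/k!\). Hence \(\det Q\geq1+t-\tau^2\geq1+t/2\).
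\end{proof}

Assume \eqref{eq:conditions}. The locally Lipschitz function \((x,e)\mapsto\ip{V_f(x)}{e}\) on \(SU\) then has derivative at most \(-1/2\) along the geodesic flow almost everywhere. By Fubini's theorem and continuity, every unit speed geodesic \(c\colon[0,l]\to U\) satisfies
\begin{equation}\label{eq:monotone}
\ip{V_f(c(l))}{c'(l)}-\ip{V_f(c(0))}{c'(0)}\leq-\frac l2 .
\end{equation}

\section{Steiner points and volumes}\label{sec:points}

\subsection{Existence of Steiner points}
If \(V_f\) has exactly one zero, we call it the \textit{Steiner point} of \(f\) and denote it by \(\St(f)\). For \(\delta>0\), we let \(\E_\delta(X)=\{f\in\E(X):\inf f\leq\delta\}\).

\begin{proposition}\label{prop:steiner}
Suppose that \(-b^2\leq\sec\leq-1\). There are \(\delta,R,\epsilon>0\), depending only on \(n\) and \(b\), such that the number \(\Lambda\) from \eqref{eq:Lambda} satisfies \eqref{eq:conditions} and the following holds. Every \(f\in\E_\delta(X)\) has a Steiner point, \(f(\St(f))\leq R-\epsilon\), and
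\[
d(\St(f),\St(f'))\leq2\sqrt n\,\norm{f-f'}_\infty
\]
for all \(f,f'\in\E_\delta(X)\) with \(\norm{f-f'}_\infty<\epsilon\). The map \(\St\) commutes with the isometries of \(X\), and \(\St(d_y)=y\) for all \(y\in X\). If \(n=2\) or \(b^2=1+\frac1{2n}\), one can take \(\delta=\frac12\log2\), so that \(\E_\delta(X)=\E(X)\).
\end{proposition}

\begin{proof}
Let \(f\in\E_\delta(X)\) attain its minimum at \(o\). By \eqref{eq:hull-distance} and \eqref{eq:f-dependence}, \(\abs{h_f-\sigma_o}\leq\delta\). Let \(x\neq o\) and write \(o=\exp_x(re)\) with \(\abs e=1\) and \(r>0\). Since \(\sigma_o(x,v)\) has the sign of \(\ip ev\),
\[
\ip{V_f(x)}{e}\geq n\int\abs{\ip ev}\,\big(\abs{\sigma_o(x,v)}-\delta\big)\,dv .
\]
Put \(\mu=\int\abs{\ip ev}\,dv\). Clearly \(\mu\leq1/\sqrt n\). For a standard Gaussian vector \(\zeta\) in \(\R^n\) we have \(\sqrt{2/\pi}=\mathbb E\abs{\zeta_1}=\mu\,\mathbb E\abs\zeta\leq\mu\sqrt n\). Lemma~\ref{lem:size} bounds \(\abs{\sigma_o(x,v)}\) from below both by \(r\abs{\ip ev}\) and by \(\log(2\abs{\ip ev}\sinh r)\). Using Jensen's inequality for \(t\log t\) in the second case, we obtain
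\begin{equation}\label{eq:inward}
\ip{V_f(x)}{e}\geq\max\big\{r-\sqrt n\,\delta,\ n\mu\big(\log(2\mu\sinh r)-\delta\big)\big\}.
\end{equation}
We now choose \(\delta\), \(r_0\) and \(R>r_0+\delta\) such that \eqref{eq:conditions} holds and the right-hand side of \eqref{eq:inward} is positive for all \(r\geq r_0\).

For arbitrary \(b\), note that \(\Lambda\to1\) as \(R\to0\). So we may fix \(R\) such that the second condition in \eqref{eq:conditions} holds, and take \(\delta=R/(3\sqrt n)\) and \(r_0=2\sqrt n\,\delta\).

If \(n=2\) or \(b^2=1+\frac1{2n}\), we take instead
\[
\delta=\tfrac12\log2,\qquad\sinh r_0=\sqrt n,\qquad \exp(2R)=10n .
\]
Then \(\E_\delta(X)=\E(X)\) by Lemma~\ref{lem:thin}. We have \(2\mu\sinh r_0\geq2\sqrt{2/\pi}>\sqrt2=\exp(\delta)\) and
\[
\exp(2r_0+2\delta)=2\big(\sqrt n+\sqrt{n+1}\big)^2<8n+4\leq\exp(2R).
\]
For \(n=2\), the first condition in \eqref{eq:conditions} holds because \(\eta=0\). For \(n\geq3\) we have \(b-1\leq\eta=\frac1{4n}\) and \(\exp(\rho)\leq20n\), so that
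\[
\Lambda\leq \exp((b-1)\rho)\cosh\rho\leq(20n)^{1/(4n)}\cdot10n\leq60^{1/12}\cdot10n\leq15n .
\]
Thus \(\eta^2n\Lambda\leq15/16\), as required.

In either case, put \(\epsilon=R-r_0-\delta\). On the closed ball of radius \(r_0\) around \(o\) we have \(f\leq R-\epsilon\), so this ball lies in \(U=\{f<R\}\). The field \(V_f\) is continuous on the ball, points strictly inwards along its boundary, and has no zeros outside of it. By Brouwer's theorem it has a zero, which is unique by \eqref{eq:monotone}. Uniqueness implies that \(\St\) is equivariant and that \(\St(d_y)=y\).

Finally, let \(\norm{f-f'}_\infty<\epsilon\), and put \(x=\St(f)\) and \(x'=\St(f')\). Then \(f(x')<R\), so \([x,x']\subset U\). By \eqref{eq:monotone} and \eqref{eq:f-dependence},
\[
\tfrac12d(x,x')\leq\abs{V_f(x')}=\abs{V_f(x')-V_{f'}(x')}\leq\sqrt n\,\norm{f-f'}_\infty . \qedhere
\]
\end{proof}

Situation \ref{it:B} is simpler. There \(\eta=0\), so \eqref{eq:monotone} holds along all geodesics of \(X\). Hence \(V_f\) points inwards on all large spheres around a given point and has a unique zero. As above, we get a \(2\sqrt2\)-Lipschitz map \(\St\colon\ell^\infty(Y)\to X\) with \(\St(d_y|_Y)=y\) for all \(y\in Y\).

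\subsection{The differential of the Steiner point}
For a semi-norm \(s\) on \(\R^n\), let \(\cB(s)\) be the set of linear maps \(B\) from \(\R^n\) to Euclidean \(n\)-space such that
\[
\norm{BL}_{\rm HS}^2\leq n\qquad\text{for all }L\in\GL(n,\R)\text{ with }s\circ L\leq\abs{\,\cdot\,},
\]
where \(\norm{\cdot}_{\rm HS}\) is the Hilbert--Schmidt norm. This set is closed and convex.

\begin{proposition}\label{prop:differential}
Let \(\Omega\subset\R^n\) be open. Let \(f\colon p\mapsto f_p\) be a Lipschitz map from \(\Omega\) to \(\E_\delta(X)\), with \(\delta\) as in Proposition~\ref{prop:steiner}, or to \(\ell^\infty(Y)\) in situation \ref{it:B}. Then \(u=\St\circ f\) is locally Lipschitz, and for almost every \(p\in\Omega\),
\[
D_pu=Q^{-1}B
\]
for some \(B\in\cB(\md_pf)\) and some \(Q\in\cQ_\Lambda\), where \(\Lambda\) satisfies \eqref{eq:conditions}.
\end{proposition}

\begin{proof}
We already know that \(u\) is locally Lipschitz, and the remaining claim is local. After shrinking \(\Omega\), we may assume that \(u(\Omega)\) is relatively compact in a small coordinate ball \(U_0\), on which Proposition~\ref{prop:field} applies to all \(f_p\) with the same \(\Lambda\). We identify the tangent spaces over \(U_0\) with \(\R^n\) by means of an orthonormal frame. Let \(\Theta_x\) be the matrix that converts coordinate components to frame components. The map \(\Phi(p,x)=V_{f_p}(x)\in\R^n\) is Lipschitz, and \(\Phi(p,u(p))=0\).

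For each \((x,v)\), the function \(p\mapsto h_{f_p}(x,v)\) is Lipschitz. By the theorems of Rademacher and Fubini, almost every \(p\) has the following property: \(\md_pf\) exists, and for almost all \((x,v)\) this function has a differential \(\alpha_{x,v}\) at \(p\). By \eqref{eq:f-dependence}, \(\abs{\alpha_{x,v}}\leq\md_pf\) as functions on \(\R^n\). For such \(p\) and almost every \(x\), dominated convergence gives
\[
\partial_p\Phi(p,x)\xi=n\int\alpha_{x,v}(\xi)\,v\,dv .
\]
The functions \(\sqrt n\,v_1,\ldots,\sqrt n\,v_n\) are orthonormal in \(L^2(dv)\). If \(\md_pf\circ L\leq\abs{\,\cdot\,}\) and \(e_1,\ldots,e_n\) is the standard basis, then Bessel's inequality yields
\[
\norm{\partial_p\Phi(p,x)L}_{\rm HS}^2\leq n\int\sum_{k=1}^n\alpha_{x,v}(Le_k)^2\,dv\leq n .
\]
Thus \(\partial_p\Phi(p,x)\in\cB(\md_pf)\). On the other hand, for every \(p\) and almost every \(x\),
\[
\partial_x\Phi(p,x)=\nabla V_{f_p}(x)\,\Theta_x+O(\abs{\Phi(p,x)}),
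\]
where the error term comes from the connection and \(-\nabla V_{f_p}(x)\in\cQ_\Lambda\).

Since \(\Phi\) need not be differentiable along the graph of \(u\), we regularize it. Let \(\Phi_k\) be the convolution of \(\Phi\), in the variable \(x\) only, with a non-negative mollifier of radius \(1/k\). Then \(\partial_x\Phi_k\) is jointly continuous. For almost every \(p\), the partial derivative \(B_k(p)=\partial_p\Phi_k(p,u(p))\) exists and lies in \(\cB(\md_pf)\), by convexity. Since \(\Phi(p,u(p))=0\), we also have
\[
\partial_x\Phi_k(p,u(p))=-Q_k(p)\,\Theta_{u(p)}+O(1/k),
\]
where \(Q_k(p)\in\cQ_\Lambda\) is the corresponding average of \(-\nabla V_{f_p}\). Writing \(D_pu\) in the frame, we find that the map \(p\mapsto\Phi_k(p,u(p))\) has differential
\[
B_k(p)-Q_k(p)D_pu+O(1/k)
\]
almost everywhere. These maps are uniformly Lipschitz and converge uniformly to zero, so their differentials converge weak-\(*\) to zero. Along a subsequence, \(B_k\) and \(Q_k\) have weak-\(*\) limits \(B\) and \(Q\). For almost every \(p\) we obtain \(B(p)=Q(p)D_pu\), with \(B(p)\in\cB(\md_pf)\) and \(Q(p)\in\cQ_\Lambda\). By Lemma~\ref{lem:det}, \(Q(p)\) is invertible.
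\end{proof}

Let \(D_pu=Q^{-1}B\) be as in the proposition and let \(\md_pf\circ L\leq\abs{\,\cdot\,}\). The inequality of arithmetic and geometric means gives \(\Jac(BL)\leq1\), with equality only if \(BL\) is a linear isometry. Together with Lemma~\ref{lem:det}, this shows that
\begin{equation}\label{eq:compress}
\Jac(D_pu\circ L)\leq1,\quad\text{with equality only if \(D_pu\circ L\) is a linear isometry.}
\end{equation}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that there is a \(2\sqrt n\)-Lipschitz map \(\St\colon\E(X)\to X\) with \(\St(d_y)=y\) such that \eqref{eq:compress} holds almost everywhere for \(u=\St\circ f\), for every Lipschitz map \(f\colon\R^n\to\E(X)\). If \(X\) is well pinched, we rescale the metric and apply Propositions~\ref{prop:steiner} and~\ref{prop:differential}. The Lipschitz bound is global since \(\E(X)\) is geodesic.

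Let now \(X\) be an arbitrary Hadamard surface. Let \(Y_k\) be the closed ball of radius \(k\) around a fixed point \(o\), and put \(\St_k(f)=\St(f|_{Y_k})\), as in situation \ref{it:B}. These maps are \(2\sqrt2\)-Lipschitz and send \(d_y\) to \(y\) for \(y\in Y_k\). In particular, the sequence \((\St_k(f))\) is bounded for each \(f\in\E(X)\), and we let \(\St(f)\) be its limit along a fixed non-principal ultrafilter. Given a Lipschitz map \(f\colon\R^2\to\E(X)\), a subsequence of \(u_k=\St_k\circ f\) converges locally uniformly to \(u=\St\circ f\). Since \(\eta=0\), the matrices \(Q^{-1}\) in Proposition~\ref{prop:differential} have operator norm at most one, and so \(D_pu_k\in\cB(\md_pf)\). In a global orthonormal frame, these differentials converge weak-\(*\) along the subsequence. Hence \(D_pu\in\cB(\md_pf)\) almost everywhere. This implies \eqref{eq:compress} and proves the claim.

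Lemma~\ref{lem:gluing}, applied to the identity of \(X\subset Z\) with \(\delta=0\), gives a \(1\)-Lipschitz map \(\iota\colon Z\to\E(X)\) with \(\iota(y)=d_y\) for \(y\in X\). Then \(P=\St\circ\iota\) is a \(2\sqrt n\)-Lipschitz retraction. Given \(\varphi\colon A\to Z\) as in Definition~\ref{def:compressing}, extend \(\iota\circ\varphi\) to a Lipschitz map \(f\colon\R^n\to\E(X)\). At almost every \(p\in A\) we have \(\md_pf\leq\md_p\varphi\) and \(D_p(P\circ\varphi)=D_p(\St\circ f)\). By \eqref{eq:compress}, \(P\) is compressing.
\end{proof}

For the equality cases we use the Riemannian version of Reshetnyak's rigidity theorem \cite{kms}: a Lipschitz map between oriented Riemannian \(n\)-manifolds whose differential is almost everywhere an orientation preserving linear isometry is a smooth local isometry.

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
(1) Let \(P\colon Z\to X\) be given by Theorem~\ref{thm:main}. By the area formula, \(P_\#T=\bb\theta\) for some \(\theta\in L^1(X)\) with
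\[
\int_X\abs\theta\leq\sum_i\int_{K_i}\abs{\theta_i(p)}\,\Jac D_p(P\circ\varphi_i)\,dp\leq\mass^{\ir}(T).
\]
Since \(P\) fixes \(X\), we have \(\partial\bb\theta=\partial\bb D\). By the constancy theorem, the integrable function \(\theta-\mathbf 1_D\) is constant. It vanishes because \(X\) has infinite volume, and the claim follows.

(2) Apply Lemma~\ref{lem:gluing} to the identification \(\partial M\to\partial D\), with \(\delta=0\). Composing with the map \(\St\) from the previous proof, we obtain a Lipschitz map \(u\colon M\to X\) which is the identity on the boundary. By \eqref{eq:compress}, applied in charts, \(\det D_pu\leq1\) almost everywhere, with equality only where \(D_pu\) is an orientation preserving isometry. As in (1), we have \(u_\#\bb M=\bb D\), that is,
\begin{equation}\label{eq:degree}
\sum_{p\in u^{-1}(x)}\operatorname{sgn}\det D_pu=\mathbf 1_D(x)\qquad\text{for almost every }x\in X .
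\end{equation}
Hence \(\vol(D)=\int_M\det Du\leq\vol(M)\).

In the case of equality, Reshetnyak's theorem shows that \(u\) is an orientation preserving local isometry on the interior of \(M\). In particular it is open there. By \eqref{eq:degree}, it therefore maps the interior of \(M\) injectively into the interior of \(D\). The compact set \(u(M)\) contains almost all of \(D\), hence all of it, and \(u(\partial M)=\partial D\). So \(u\) is a Riemannian isometry between the interiors, and thus an isometry between their metric completions \(M\) and \(D\). The converse is clear.
\end{proof}

To treat closed manifolds, we must pass from closed geodesics to distances. Let \(X/\Gamma\) be a closed negatively curved manifold with universal cover \(X\), and write \(\ell(\gamma)\) for the translation length of \(\gamma\in\Gamma\). The geodesic flow is a mixing Anosov flow, so Bowen's specification theorem \cite{bowen} applies. For every \(\epsilon>0\) it provides \(\tau>0\) such that each geodesic segment, of length \(t\) say, is \(\epsilon\)-shadowed by a segment of a closed geodesic with period in \([t,t+\tau]\). We lift this to \(X\), with \(\epsilon\) smaller than the injectivity radius. Then for all \(x,y\in X\) there are \(\gamma\in\Gamma\) and a unit speed axis \(c\) of \(\gamma\), with \(\gamma c(0)=c(\ell(\gamma))\), such that \(c(0)\) and \(c(d(x,y))\) are \(\epsilon\)-close to \(x\) and \(y\), respectively, and
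\begin{equation}\label{eq:closing}
0\leq\ell(\gamma)-d(x,y)\leq\tau,\qquad d(y,\gamma x)\leq\ell(\gamma)-d(x,y)+2\epsilon .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We may assume that \(\deg F>0\). After rescaling both metrics, the universal cover \(X\) of \(N\) satisfies \(-b^2\leq\sec\leq-1\), where \(n=2\) or \(b^2=1+\frac1{2n}\). Let \(\tilde F\colon\tilde M\to X\) be a lift of \(F\). It is equivariant with respect to \(F_*\colon\pi_1(M)\to\pi_1(N)\). As \(\deg F\neq0\), the group \(\Gamma=F_*\pi_1(M)\) has finite index, and so \(X/\Gamma\) is closed.

We claim that there is \(C\geq0\) such that
\begin{equation}\label{eq:additive}
d(\tilde F(p),\tilde F(q))\leq d_{\tilde M}(p,q)+2C\qquad\text{for all }p,q\in\tilde M .
\end{equation}
Fix \(m\in\tilde M\), put \(o=\tilde F(m)\), and fix \(\epsilon\) and \(\tau\) as above. Given \(\alpha\in\pi_1(M)\), choose \(\gamma\in\Gamma\) satisfying \eqref{eq:closing} for \(x=o\) and \(y=F_*(\alpha)o\). The element \(F_*(\alpha)^{-1}\gamma\) moves \(o\) by at most \(\tau+2\epsilon\). Hence it equals \(F_*(\beta)\) for some \(\beta\) in a finite subset of \(\pi_1(M)\) that does not depend on \(\alpha\). By the assumption on \(F\),
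\[
d(o,F_*(\alpha)o)\leq\ell(F_*(\alpha\beta))\leq d_{\tilde M}(m,\alpha\beta m)\leq d_{\tilde M}(m,\alpha m)+d_{\tilde M}(m,\beta m).
\]
This proves \eqref{eq:additive} on the orbit of \(m\). The general case follows because \(M\) is compact.

By Lemma~\ref{lem:gluing}, there is an equivariant \(1\)-Lipschitz map \(\iota\colon\tilde M\to\E(X)\). Let \(\St\colon\E(X)\to X\) be the equivariant map of Proposition~\ref{prop:steiner}. Then \(\St\circ\iota\) descends to a Lipschitz map \(u\colon M\to N\), and the geodesic homotopy in \(X\) shows that \(u\) is homotopic to \(F\). By \eqref{eq:compress},
\[
\deg F\cdot\vol(N)=\int_M\det Du\leq\vol(M).
\]
If equality holds, then \(Du\) is almost everywhere an orientation preserving isometry. So \(u\) is a local isometry between closed manifolds, and hence a Riemannian covering. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mls}]
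The manifolds have the same dimension, being closed and homotopy equivalent. Since \(N\) is strictly \(\frac14\)-pinched, the Anosov splitting of its geodesic flow is of class \(C^1\) by \cite{hirsch-pugh}. Hamenst\"adt \cite{hamenstadt} proved that two closed negatively curved manifolds with the same marked length spectrum have the same volume if one of them has a \(C^1\) Anosov splitting. Thus \(\vol(M)=\vol(N)\).

The construction of \(u\colon M\to N\) in the previous proof only requires that \(F_*\pi_1(M)\) has finite index, so it applies to the given homotopy equivalence. After lifting \(u\) to the orientation covers, if necessary, the equality case of that proof shows that \(u\) is a Riemannian covering. It induces an isomorphism of fundamental groups and is therefore an isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
After rescaling, the universal cover \(X\) of \((N,g)\) satisfies \(-b^2\leq\sec\leq-1\) for some \(b\). Let \(\delta\) be given by Proposition~\ref{prop:steiner}. Choose \(\epsilon\leq\delta/4\) and \(\tau\) as in \eqref{eq:closing}, and put \(\kappa=\min\{1,\delta/\tau\}\). Let \(d'\) be the distance on \(X\) induced by \(g'\). For \(x,y\in X\) and \(\gamma\) as in \eqref{eq:closing}, the assumptions on \(g'\) give
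\[
\ell(\gamma)\leq d'(x,\gamma x)\leq d'(x,y)+(1+\kappa)\big(\ell(\gamma)-d(x,y)+2\epsilon\big).
\]
Hence \(d(x,y)\leq d'(x,y)+\kappa\tau+4\epsilon\leq d'(x,y)+2\delta\). Lemma~\ref{lem:gluing}, applied to the identity \((X,d')\to(X,d)\), yields an equivariant \(1\)-Lipschitz map \(\iota\colon(X,d')\to\E_\delta(X)\). So \(\St\circ\iota\) is defined and descends to a Lipschitz map \(u\colon(N,g')\to(N,g)\) homotopic to the identity. Passing to the orientation cover if necessary, we conclude from \eqref{eq:compress} that \(\vol(N,g)\leq\vol(N,g')\). In the case of equality, \(u\) is a Riemannian covering homotopic to the identity, and hence an isometry. The converse is clear.
\end{proof}

\end{document}
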